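# SHARP PHASE TRANSITION FOR THE VACANT SET OF THE POISSON BOOLEAN MODEL

Claude

*Autonomous unpublished manuscript*

We study the complement of the Poisson Boolean model in dimension $d\ge3$. The radii may be unbounded: we only require one moment, of an order that depends on $d$. We prove that the phase transition is sharp on both sides. Above the critical intensity, the diameter of the vacant component of the origin has an exponential tail. Below it, the vacant set percolates in slabs and large vacant components are locally unique. We also obtain moments of the diameter of bounded vacant components at every noncritical intensity.

**1. Introduction.** Center independent balls, with radii distributed as a random variable $R$, at the points of a Poisson process of intensity $\lambda$ in $\mathbb R^d$. Let $\Sigma$ be their union and let $V$ be its complement, the vacant set. Gouéré [12] proved that $\Sigma$ has only bounded components for small $\lambda$ exactly when $E(R^d)$ is finite, and he determined which moments their diameters then have. Penrose [16] and Ahlberg, Tassion and Teixeira [2] showed that, under the same condition, $V$ percolates for small $\lambda$. These results are perturbative. The sharpness problem asks whether the behavior seen at very small or very large $\lambda$ persists up to the critical point.

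In the plane, this was settled for both $\Sigma$ and $V$ in [1]. In higher dimensions, much is known about $\Sigma$. Duminil-Copin, Raoufi and Tassion [11] proved subcritical sharpness when $E(R^{5d-3})$ is finite. Dembin and Tassion [8] proved it for all but countably many power laws, and they proved supercritical sharpness whenever $E(R^d)$ is finite.

Much less is known about $V$ when $d\ge3$. Exponential decay in the nonpercolating phase is stated in [11] for bounded radii only. We know of no published result covering the whole percolating phase; see [7] for a list of the models where such a result is available. Large balls explain the difference. For $\Sigma$, a ball of radius $r$ is a shortcut, and a chain of small balls can imitate it at a cost polynomial in $r$. For $V$, it is an obstacle. Imitating it requires a closed surface, whose probability may be of order $\exp(-cr^{d-1})$.

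In this paper, we prove both halves of sharpness for $V$, in every dimension $d\ge3$, when $E(R^{200d^2})$ is finite. This exponent is surely not optimal, and we do not reach the natural condition $E(R^d)<\infty$. We make no claim at the critical point itself.

The proof is a dichotomy on the probability $\pi(r)$ that balls of radius at most $r$ enclose a given ball of radius $2r$ within a polynomial distance.

- If $\pi(r)$ is smaller than a fixed negative power of $r$ at one large scale, we prove local uniqueness at a polynomially larger scale. The renormalization of [12] then takes care of the larger balls.
- If this never happens, then obstacles can be imitated at polynomial cost after all. We can then exchange all large balls for a slight increase of the intensity. This reduces the question to bounded radii, for which $\pi$ decays exponentially in the percolating phase.

Several ingredients are adapted from earlier work. The first case combines the counting argument of Aizenman, Kesten and Newman [3] with a surgery in the spirit of Cerf [6] and of [11]. It also uses nested boxes, as do Benjamini and Tassion [4]. The second case is a scale-by-scale interpolation, as in [9] and [17]. Bounded radii are handled by the method of Grimmett and Marstrand [14].

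**2. Notation and statement of the main results.** We fix $d\ge3$. We write $B(x,r)$ for the *closed* Euclidean ball, and we set $\Lambda(t)=[-t,t]^d$. The symbol $|\cdot|$ denotes volume or cardinality.

Let $m$ be a finite measure on $]0,+\infty[$ with a finite moment of order $d$. Under $P_m$, $\xi$ is a Poisson process on $\mathbb R^d\times]0,+\infty[$ with intensity $dx\,m(dr)$. We identify $(x,r)$ with $B(x,r)$. Almost surely, each bounded set meets finitely many balls, so the set
$$V=\mathbb R^d\setminus\bigcup_{b\in\xi}b$$
is open. We write $A\leftrightarrow A'$ if a path in $V$ joins $A$ to $A'$, and $A\leftrightarrow\infty$ if $A$ meets an unbounded component of $V$. We set
$$\lambda^*(m)=\sup\{\lambda\ge 0:P_{\lambda m}(0\leftrightarrow\infty)>0\}.$$

Let $\nu$ be a probability measure on $]0,+\infty[$ and let $\nu_r$ be its restriction to $]0,r]$. Let $U(n)$ be the event that exactly one component of $V\cap\Lambda(4n)$ meets both $\Lambda(n)$ and $\partial\Lambda(4n)$.

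THEOREM 2.1. *Assume that $\int r^{200d^2}\nu(dr)$ is finite. Then the following hold:*

1. *if $\lambda>\lambda^*(\nu)$, there exist $c,C>0$ such that $P_{\lambda\nu}(0\leftrightarrow\partial B(0,n))\le Ce^{-cn}$ for all $n$;*
2. *if $\lambda<\lambda^*(\nu)$, then $P_{\lambda\nu}(U(n))$ tends to $1$, and there exists $w$ such that $V\cap(\mathbb R^2\times[-w,w]^{d-2})$ almost surely has an unbounded component.*

*Moreover, $\lambda^*(\nu_r)$ converges to $\lambda^*(\nu)$ as $r$ tends to infinity.*

Let $D$ be the diameter of the component of $V$ containing $0$, with $D=0$ if $0\notin V$.

THEOREM 2.2. *Let $s>0$. If $\int r^{200d^2+50ds}\nu(dr)$ is finite, then $E_{\lambda\nu}(D^s1_{D<\infty})$ is finite for all $\lambda\ne\lambda^*(\nu)$.*

**3. Proofs.** From now on, $\int r^{200d^2}\nu(dr)$ is finite. As $\lambda^*(\nu_r)$ is nonincreasing in $r$, we can define
$$\lambda_\infty=\lim_{r\to\infty}\lambda^*(\nu_r)\ge\lambda^*(\nu).$$
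In Sections 3.1–3.3, we fix $\lambda\in\,]0,\lambda_\infty[$. Constants $c,C>0$ may depend on $d$, $\nu$, $\lambda$ and other fixed parameters, but never on the scale. For large real $r$, we set
$$M=r^{50d},\qquad L=M/(3d),\qquad \pi(r)=P_{\lambda\nu_r}\big(B(0,2r)\not\leftrightarrow\partial B(0,M)\big).$$

We use the Mecke formula, Russo's formula and the Harris–FKG inequality ([15], Chapters 4, 19 and 20). A ball $b$ is *pivotal* for an increasing event $E$ if $\xi\notin E$ and $\xi+b\in E$. We also need the following four facts, where $\mu$ denotes the intensity of $\xi$.

(a) If $E$ is increasing and $F$ depends only on the balls in a set $\mathcal B$, then the covariance identity ([15], Chapter 20) gives
$$\operatorname{Cov}(1_E,1_F)\le\int_{\mathcal B}P(b\text{ is pivotal for }E)\,\mu(db).$$

(b) Let $y$ be a point of a cube $\Lambda$ and let $\mathcal C(y)$ be its component in $V\cap\Lambda$. Let $Z$ be the set of all balls that meet $\{y\}\cup\overline{\mathcal C(y)}$. Then $\xi\cap Z$ determines $\mathcal C(y)$ and, given $\xi\cap Z$, the process $\xi\setminus Z$ is Poisson with intensity $\mu$ restricted to $Z^c$. Indeed, changing $\xi$ outside $Z$ changes neither $\mathcal C(y)$ nor $Z$, so the claim follows from the multivariate Mecke formula. The same holds if the balls in a deterministic set are frozen beforehand.

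(c) Any $n\ge1$ spheres or hyperplanes cut $\mathbb R^d$ into at most $Cn^d$ connected regions [18].

(d) If $\Gamma$ is a discrete cube and $T\subset\Gamma$ satisfies $|T|\le|\Gamma|/2$, then at least $c|T|^{(d-1)/d}$ nearest-neighbor edges join $T$ to $\Gamma\setminus T$ [5].

3.1. *Proof of an inequality for local uniqueness.* In this subsection, $r$ is large, $P=P_{\lambda\nu_r}$ and $\mu=\lambda\,dx\,\nu_r$. We write $\varepsilon(r)$ for any quantity that is $O(M^{-j})$ for every $j$, and we call an event of probability $\varepsilon(r)$ *negligible*. The goal is the following estimate.

PROPOSITION 3.1. *We have $P(U(L/4)^c)\le CM^{2d+1}\pi(r)+\varepsilon(r)$.*

A *cluster* is a component of $V\cap\Lambda(L)$ that meets $\partial\Lambda(L)$. It *touches* a set if its closure meets that set. Let $K=K(\xi)$ be the number of clusters.

Adding a ball that lies in the interior of $\Lambda(L)$ leaves $V\cap\partial\Lambda(L)$ unchanged and refines its partition into clusters. Hence $K$ cannot decrease, and $K$ is unchanged only if the partition is unchanged. Every ball added or removed below lies in the interior of $\Lambda(L)$. For such a ball $b$, we set
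$$p(b)=P(K(\xi+b)>K(\xi)),\qquad a(b)=P(\text{two distinct clusters touch }b).$$

For $t\le L/2$, let $\mathcal B(t)$ be the set of balls of radius at most $r$ centered in $\Lambda(t)$, and let
$$\beta(t)=\int_{\mathcal B(t)}p\,d\mu,\qquad \Gamma(t)=(r/d)\mathbb Z^d\cap\Lambda(t).$$
A point $z\in\Gamma(t)$ is a *contact point* if two distinct clusters touch $B(z,3r)$. Let $N(t)$ be the number of contact points in $\Gamma(t)$. We will bound $N$ in terms of $\beta$, and then $\beta$ in terms of $N$.

We first need a polynomial lower bound on connection probabilities.

LEMMA 3.2. *If $s\ge1$ and $\|y-z\|\le s$, then $P(y\leftrightarrow z\text{ in }B(y,s+1))\ge cs^{-2d}$.*

PROOF. It suffices to prove this under $P_{\lambda\nu}$. If $\|y-z\|\le1$, we ask that $B(y,1)$ be vacant. We may therefore assume that $\|y-z\|=s$.

For $i\in\mathbb Z^d$, let $G_i=\{B(si,ds)\leftrightarrow\partial B(si,2ds)\}$. Under $P_{\lambda\nu_s}$, the range of dependence of these events is bounded in terms of $d$ only. As $\lambda<\lambda^*(\nu_s)$, the indices for which they occur percolate. By the Peierls argument, $P_{\lambda\nu_s}(G_0)\ge c$.

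With probability at least $c$, no ball of radius larger than $s$ meets $B(0,2ds)$. Hence $P_{\lambda\nu}(G_0)\ge c$. Covering $B(0,ds)$ by $Cs^d$ unit balls, we obtain
$$P_{\lambda\nu}(B(y,1)\leftrightarrow\partial B(y,s))\ge cs^{-d}.$$
We now cover $\partial B(y,s)$ by $Cs^{d-1}$ unit balls centered on it. By rotation invariance, $B(y,1)$ is joined to $B(z,1)$ in $B(y,s)$ with probability at least $cs^{-2d}$. By the Harris–FKG inequality, requiring that these two unit balls be vacant costs a constant factor. $\square$

The next lemma turns a near contact between two clusters into a ball that touches both. Removing this ball need not merge them, which is why $a$ appears on both sides of (2).

LEMMA 3.3. *Let $x\in\Lambda(L/2)$. For each fixed $s_0$ and all $s\le s_0$,*
$$a(B(x,s))\le C(s_0)\int_{b\cap B(x,s)\neq\varnothing}p(b)\,\mu(db).\tag{1}$$
*For all $s\in[1,4r]$,*
$$a(B(x,s))\le Cs^{4d}\int_{b\cap B(x,4s)\ne\varnothing}(p(b)+a(b))\,\mu(db).\tag{2}$$

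PROOF. Let $A$ be compact, let $\mathcal B_A$ be the set of balls that meet $A$, and let $\xi^A=\xi\setminus\mathcal B_A$. We restore the balls of $\xi\cap\mathcal B_A$ at independent uniform times in $[0,1]$. At each time, the law of the configuration has density at most $e^{\mu(\mathcal B_A)}$ with respect to $P$. Counting the jumps of $K$ with the Mecke formula, we obtain
$$P(K(\xi^A)<K(\xi))\le e^{\mu(\mathcal B_A)}\int_{\mathcal B_A}p\,d\mu.\tag{3}$$
If two clusters touch $A=B(x,s)$, they are merged in $\xi^A$. This proves (1).

To prove (2), we cover $B(x,s)$ by $Cs^d$ unit balls centered in it. Suppose that distinct clusters touch two of them, $B(y,1)$ and $B(z,1)$, and let $A$ be the union of these two balls. Either $K(\xi^A)<K(\xi)$, or $\xi^A$ belongs to the event $E$ that $y$ and $z$ lie in distinct clusters. Here $\mu(\mathcal B_A)\le C$, so $P(\xi^A\in E)\le CP(E)$. There are at most $Cs^{2d}$ pairs $(y,z)$. In view of (3), it remains to show that
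$$cs^{-2d}P(E)\le\int_{b\cap B(x,4s)\ne\varnothing}(p(b)+a(b))\,\mu(db).\tag{4}$$

We use (b) and condition on $\zeta=\xi\cap Z$. Suppose that $\mathcal C(y)$ is a cluster that does not contain $z$. Then $E$ is the event that $z$ is joined to $\partial\Lambda(L)$, which is decreasing in $\xi\setminus Z$. Let $F$ be the event that some path from $z$ to $y$ in $B(x,4s)$ avoids the balls of $\xi\setminus Z$. It is also decreasing, and its conditional probability is at least $cs^{-2d}$ by Lemma 3.2. Therefore
$$P(E\cap F)\ge cs^{-2d}P(E).$$

On $E\cap F$, this path must hit a ball of $\zeta$. The first one that it hits, starting from $z$, meets $B(x,4s)$ and is touched by both $\mathcal C(y)$ and $\mathcal C(z)$. By the Mecke formula,
$$P(E\cap F)\le\int_{b\cap B(x,4s)\ne\varnothing}P(\text{two distinct clusters of }\xi+b\text{ touch }b)\,\mu(db).$$
When $b$ is removed, these two clusters either merge or remain distinct. The integrand is thus at most $p(b)+a(b)$, and (4) follows. $\square$

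Since large balls are rare, the term $a(b)$ in (2) can be absorbed.

LEMMA 3.4. *If $t+r^3\le L/2$, then $E(N(t))\le Cr^{5d}\beta(t+r^3)+\varepsilon(r)$.*

PROOF. We set
$$I(t,s)=\int_{\Lambda(t)}a(B(x,s))\,dx,\qquad \alpha(t)=\lambda\int(1+s)^dI(t,s)\,\nu_r(ds).$$
Let $s\in[1,4r]$. A given ball of radius $q\le r$ meets $B(x,4s)$ for a set of $x$ of volume at most $Cs^d(1+q)^d$. Integrating (2), we get
$$I(t,s)\le Cs^{5d}\big(r^d\beta(t+17r)+\alpha(t+17r)\big).\tag{5}$$
In the same way, (1) gives $I(t,s)\le C(s_0)r^d\beta(t+17r)$ for $s\le s_0$.

We choose $s_0\ge1$, independently of $r$, so that $\int_{]s_0,+\infty[}s^{6d}\nu(ds)$ is small. We use (5) for $s>s_0$ and the other bound for $s\le s_0$. This yields
$$\alpha(t)\le Cr^d\beta(t+17r)+\tfrac12\alpha(t+17r).$$
We iterate this $\lceil r\rceil$ times. As $\alpha\le CM^d$ and $\beta$ is nondecreasing,
$$\alpha(t)\le Cr^d\beta(t+17r\lceil r\rceil)+\varepsilon(r).$$
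Finally, $B(z,3r)\subset B(x,4r)$ when $\|x-z\|\le r$, so $E(N(t))\le Cr^{-d}I(t+r,4r)$. The result now follows from (5). $\square$

We turn to the converse bound. This is where isoperimetry beats square-root fluctuations, since $(d-1)/d>1/2$.

LEMMA 3.5. *Fix $\delta>0$. If $L/4\le t$ and $t+\delta L\le t'\le L/2$, then*
$$\beta(t)\le Cr^{2d+1}\big(M^{-1/6}E(N(t'))+M^{2d}\pi(r)\big)+\varepsilon(r).$$

PROOF. We write $\Gamma=\Gamma(t')$, $N=N(t')$ and $\mathcal B=\mathcal B(t)$. Let $G$ be the event that each ball $B(z,2r)$, $z\in\Gamma(L/2)$, meets a cluster. As the diameter of $\Lambda(L)$ is less than $M$,
$$P(G^c)\le M^d\pi(r).\tag{6}$$

Let $H$ be the event that each of these balls meets at most $r^{d+1}$ clusters. We cover each of them by $Cr^d$ open unit balls. Outside a negligible event, each unit ball meets at most $r^{1/(2d)}$ balls of $\xi$, hence at most $Cr^{1/2}$ clusters by (c). Thus $H^c$ is negligible. By (c) again, all the variables below have second moments polynomial in $M$. Negligible events therefore contribute $\varepsilon(r)$ to their expectations.

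For a cluster $\mathcal C$, let $T(\mathcal C)$ be the set of $z\in\Gamma$ such that $\mathcal C$ meets $B(z,2r)$. We call $\mathcal C$ *large* if $|T(\mathcal C)|>|\Gamma|/2$, and *small* otherwise. Let $K_1$ and $K_0$ be the numbers of large and small clusters. Let $W=\xi(\mathcal B)-\mu(\mathcal B)$. By the Mecke formula, and since $E(W)=0$,
$$\beta(t)\le\int_{\mathcal B}E\big(K(\xi+b)-K(\xi)\big)\mu(db)=E(KW)=E(K_0W)+E((K_1-1)W).\tag{7}$$

*Small clusters.* Let $Z(\mathcal C)$ be the set of all balls in $\mathcal B$ touched by $\mathcal C$, and let
$$h(\mathcal C)=\xi(Z(\mathcal C))-\mu(Z(\mathcal C)).$$
We condition on $\xi\setminus\mathcal B$ and choose a point $y_i$ in each component of $V\cap\partial\Lambda(L)$. Then
$$K_0=\sum_i\frac{1_{\{\mathcal C(y_i)\text{ is small}\}}}{|\{j:y_j\in\mathcal C(y_i)\}|}.$$
Applying (b) to each term, we obtain
$$E(K_0W)=E\Big(\sum_{\mathcal C\text{ small}}h(\mathcal C)\Big).$$

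By (b) again, for each $i$ and each $\theta\in\,]0,1]$, the variable
$$\exp\big(\theta\,\xi(Z(\mathcal C(y_i)))-(e^\theta-1)\mu(Z(\mathcal C(y_i)))\big)$$
is a conditional expectation of $\exp(\theta\xi(\mathcal B)-(e^\theta-1)\mu(\mathcal B))$, so it has mean $1$. Outside a negligible event, it is at most $e^r$ for all $i$ and all $\theta=2^{-j}$ with $j$ an integer in $[0,r]$. For these $\theta$ and all clusters, we then have
$$\theta h(\mathcal C)\le r+\theta^2\mu(Z(\mathcal C)).$$

If $Z(\mathcal C)$ is empty, then $h(\mathcal C)=0$. Otherwise, $\mathcal C$ comes within distance $r$ of $\Lambda(t)$ and leaves $\Lambda(t')$, so $|T(\mathcal C)|\ge cM/r$. Moreover, $\mu(Z(\mathcal C))\le Cr^d|T(\mathcal C)|$. Taking $\theta$ of order $(r^d|T(\mathcal C)|)^{-1/2}$, we find
$$h(\mathcal C)\le Cr^{1+d/2}|T(\mathcal C)|^{1/2}\le Cr^{1+d/2}(r/M)^{1/6}|T(\mathcal C)|^{2/3}.$$

On $G$, every point of $T(\mathcal C)$ with a neighbor in $\Gamma\setminus T(\mathcal C)$ is a contact point. If $\mathcal C$ is small, (d) provides at least $c|T(\mathcal C)|^{2/3}$ such points. On $H$, each point belongs to at most $r^{d+1}$ sets $T(\mathcal C)$. Outside a negligible event, we thus have
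$$\sum_{\mathcal C\text{ small}}h(\mathcal C)\le Cr^{2d+1}\big(M^{-1/6}N+M^d1_{G^c}\big).\tag{8}$$

*Large clusters.* Suppose that $G$ occurs, and remove the contact points from $\Gamma$. For each remaining point $z$, exactly one cluster touches $B(z,3r)$. This cluster meets $B(z,2r)$, and it is the same for neighboring points.

By (d), the remaining components of size at most $|\Gamma|/2$ have total size at most $CN^{d/(d-1)}$. Hence, if $N\le c(M/r)^{d-1}$ with $c$ small enough, some component contains more than half of $\Gamma$. Its cluster is then the only large one, so $K_1=1$.

Outside a negligible event, we have $K_1\le2r^{d+1}$ and $|W|\le rM^{d/2}$. Therefore
$$|(K_1-1)W|\le Cr^{d+2}M^{d/2}\big((r/M)^{d-1}N+1_{G^c}\big).$$
As $d\ge3$, this is bounded by the right-hand side of (8). We conclude by (6) and (7). $\square$

PROOF OF PROPOSITION 3.1. Fix an integer $J$ and set $t_i=L/4+iL/(4J)$ for $0\le i\le J$. Since $r^{7d+1}M^{-1/6}\le r^{-3}$, Lemmas 3.4 and 3.5 give, for large $r$,
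$$E(N(t_i))\le r^{-1}E(N(t_{i+1}))+CM^{2d+1}\pi(r)+\varepsilon(r).$$
As $N(t_J)\le M^d$, we obtain
$$E(N(L/4))\le r^{-J}M^d+CM^{2d+1}\pi(r)+\varepsilon(r).$$
The constant in front of $M^{2d+1}\pi(r)$ can be taken independent of $J$ once $r$ is large, because $r^{7d+1}=o(M)$. Since $J$ is arbitrary, the term $r^{-J}M^d$ can be absorbed into $\varepsilon(r)$.

On $G\cap\{N(L/4)=0\}$, one and the same cluster touches the balls $B(z,3r)$, $z\in\Gamma(L/4)$, and no other cluster does. These balls cover $\Lambda(L/4)$, and this cluster meets $B(0,2r)$. So $U(L/4)$ occurs, and the result follows from (6). $\square$

3.2. *Proof of the existence of a good scale.* We begin with bounded radii. A *cell* is a cube $z+[0,1[^d$ with $z\in\mathbb Z^d$. To *empty* a cell is to delete the balls centered in it.

LEMMA 3.6. *Let $\rho$ be such that $\nu_\rho\ne0$, and let $0<\lambda'<\lambda^*(\nu_\rho)$. Then $P_{\lambda'\nu_\rho}(B(0,n)\not\leftrightarrow\infty)\le Ce^{-cn}$ for all $n$.*

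PROOF. It suffices to find $\ell$ such that, with positive probability, $0\leftrightarrow\infty$ in $\mathbb R^2\times[-2\ell,2\ell]^{d-2}$. Indeed, translates of this event in the last direction, at spacing $4\ell+3\rho$, are independent.

Fix $\lambda'<\lambda_1<\lambda_2<\lambda^*(\nu_\rho)$ and let $\xi$ have law $P_{\lambda_1\nu_\rho}$. If $Y'$ and $Y$ are Poisson variables with means $u'<u$, then
$$\sup_{j\ge1}\frac{P(Y'\ge j)}{P(Y\ge j)}<1.$$
Hence there exists $\eta>0$ with the following property: if the cells are emptied independently, each with probability at most $\eta$, then what remains of $\xi$ dominates a process of law $P_{\lambda'\nu_\rho}$. It is enough to prove percolation in a slab after such an emptying.

For any $\delta>0$, we can choose $k$ so large that, whenever $\|x-v\|=s>k$,
$$P_{\lambda_2\nu_\rho}\big(B(x,k)\leftrightarrow B(v,s/100)\text{ in }B(x,s)\big)\ge1-\delta.\tag{9}$$
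To see this, cover $\partial B(x,s)$ by a number $j=j(d)$ of such balls. By rotation invariance and the Harris–FKG inequality, the $j$th power of the failure probability is at most $P_{\lambda_2\nu_\rho}(B(0,k)\not\leftrightarrow\infty)$. By ergodicity, this tends to $0$ as $k$ grows.

*The exploration.* To each edge of the lattice $\ell\mathbb Z^2\times\{0\}^{d-2}$, we attach two independent *rounds*. A round empties each cell within distance $4\ell$ of the midpoint of the edge, independently with probability $\eta/1000$. We add one initial round near the origin. For large $\ell$, each cell takes part in fewer than $1000$ rounds.

We grow a connected set $X$ that is vacant once the rounds used so far are applied. We only ever examine $\xi$ in the cells within distance $\rho$ of $X$. A lattice site $v$ is *reached* once we have found a ball $B(x,k)\subset X$ with $\|x-v\|\le\ell/4$. With positive probability, the initial round allows us to start from $X=B(0,k)$.

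Suppose that $v$ is reached, with ball $B(x,k)$, and that $v'$ is an unreached neighbor along an edge that has not been tested. We test this edge as follows. Set
$$s=\|x-v'\|,\qquad T=B(v',s/100),\qquad \rho'=2\rho+\sqrt d.$$
Let $F$ be the closed $\rho'$-neighborhood of $X$. It contains every ball centered in an examined cell.

Assume first that $F\cap T=\varnothing$. Call $y\in F$ an *exit* if some path in $B(x,s)$ goes from $y$ to $T$ and, except at $y$, avoids $F$ and the balls of $\xi$. Let $Q$ be the set of cells containing an exit.

Resampling the examined cells does not change $Q$, and it produces a process independent of the past. Add to this process an independent one with law $P_{(\lambda_2-\lambda_1)\nu_\rho}$. The added balls cover all the cells of $Q$ with probability at least $c_0^{|Q|}$, for some $c_0>0$. In that case the event in (9), with $v'$ in place of $v$, fails, because the last point in $F$ of a vacant path would be an exit. Therefore, conditionally on the past,
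$$P(|Q|\le n_0)\le\delta c_0^{-n_0}\quad\text{for every }n_0.$$

If the first round empties all the cells within distance $\rho'+\rho+1$ of an exit, then $X$ is joined to $T$ inside $B(v,2\ell)$. We choose $n_0$ so that this has probability at least $0.99$ when $|Q|>n_0$. We then take $\delta=c_0^{n_0}/100$ and the corresponding $k$. These choices do not depend on $\ell$.

After the first round, we add to $X$ the components of the current vacant set in $B(v,2\ell)$ that meet $X$. The new set is determined by the cells within distance $\rho$ of it, so the other cells keep their original law. If $F\cap T\ne\varnothing$, we skip this round. In both cases, with conditional probability at least $0.98$, the set $X$ now comes within distance $\rho'$ of $T$.

For large $\ell$, the set $X$ then contains points at every distance between $\ell/8$ and $\ell/4$ from $v'$. If $\ell$ is large enough, with probability at least $0.99$ the second round empties all the cells within distance $k+\rho$ of one such point $x'$. We add $B(x',k)$ to $X$, and $v'$ is reached.

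Each test thus succeeds with conditional probability at least $0.97$. By comparison with bond percolation on $\mathbb Z^2$, infinitely many sites are reached with positive probability. The set $X$ stays in the required slab. $\square$

We now return to unbounded radii. The following lemma is the second case of the dichotomy.

LEMMA 3.7. *There exist arbitrarily large $r$ such that $\pi(r)\le M^{-3d}$.*

PROOF. Suppose, on the contrary, that $\pi(s)\ge s^{-150d^2}$ for all large $s$. Fix $\lambda'\in\,]\lambda,\lambda_\infty[$ and set
$$\gamma(s)=\lambda'^2|B(0,2)|\,s^{200d^2}\nu(]s,2s]).$$
By the moment assumption, we can fix a large power of two $\rho$ such that $\sum_{j\ge0}\gamma(2^j\rho)\le\lambda'-\lambda$.

Let $r>\rho$ be a power of two, and let $E$ be the increasing event $\{B(0,2r)\not\leftrightarrow\partial B(0,M)\}$. We claim that, if $\rho\le s\le r/2$ and $\lambda\le u\le\lambda'-\gamma(s)$, then
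$$P_{u\nu_{2s}}(E)\le P_{(u+\gamma(s))\nu_s}(E).\tag{10}$$

For $t\in[0,1]$, let $P^t$ correspond to the measure $(u+t\gamma(s))\nu_s+(1-t)u(\nu_{2s}-\nu_s)$. Set
$$\Pi=\iint P^t(B(x,q)\text{ is pivotal for }E)\,dx\,\nu_s(dq),\qquad E_x=\{\xi+B(x,2s)\in E\}.$$
By Russo's formula,
$$\frac d{dt}P^t(E)\ge\gamma(s)\Pi-\lambda'\nu(]s,2s])\int\big(P^t(E_x)-P^t(E)\big)\,dx.\tag{11}$$

Let $F_x$ be the event that every path from $B(x,2s)$ to $\partial B(x,s^{50d})$ meets a ball of radius at most $s$. It is increasing, and $P^t(F_x)\ge\pi(s)$.

A path from $B(0,2r)$ to $\partial B(0,M)$ has diameter larger than $2s^{50d}$. On $F_x$, such a path cannot both be vacant and meet $B(x,2s)$. Hence $E_x\cap F_x\subset E$, and the Harris–FKG inequality gives
$$\operatorname{Cov}(1_E,1_{F_x})\ge\pi(s)\big(P^t(E_x)-P^t(E)\big).$$
The event $F_x$ depends only on the balls of radius at most $s$ centered in $B(x,2s^{50d})$. Using (a) and integrating over $x$, we obtain
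$$\int\big(P^t(E_x)-P^t(E)\big)\,dx\le\frac{\lambda'|B(0,2s^{50d})|}{\pi(s)}\,\Pi\le\lambda'|B(0,2)|\,s^{200d^2}\Pi.$$
The right-hand side of (11) is therefore nonnegative, which proves (10).

We apply (10) successively with $s=r/2,r/4,\dots,\rho$. Since $\lambda'<\lambda^*(\nu_\rho)$, Lemma 3.6 gives
$$\pi(r)=P_{\lambda\nu_r}(E)\le P_{\lambda'\nu_\rho}(E)\le Ce^{-cr}.$$
For large $r$, this contradicts our assumption. $\square$

3.3. *Proof of supercritical behavior.* We pass from one good scale to all scales by the renormalization of [12].

LEMMA 3.8. *Let $s\ge0$ and $\kappa=200d^2+50ds$, and assume that $\int r^\kappa\nu(dr)$ is finite. Under $P_{\lambda\nu}$, the set $V$ almost surely percolates in some slab $\mathbb R^2\times[-w,w]^{d-2}$. Moreover, for all $n\ge1$,*
$$P_{\lambda\nu}(B(0,n)\not\leftrightarrow\infty)\le Cn^{d-\kappa}\tag{12}$$
*and*
$$P_{\lambda\nu}(U(n)^c)\le Cn^{-s-1}.\tag{13}$$

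PROOF. Let $G_r=U(L/4)\cap\{B(0,2r)\leftrightarrow\partial B(0,M)\}$. This event depends only on $V\cap B(0,M)$. The probability that a ball of radius larger than $r$ meets $B(0,M)$ is at most $CM^dr^{d-\kappa}$. By Proposition 3.1,
$$P_{\lambda\nu}(G_r^c)\le CM^{2d+1}\pi(r)+CM^dr^{d-\kappa}+\varepsilon(r).\tag{14}$$
By Lemma 3.7, the right-hand side tends to $0$ along a sequence of values of $r$ tending to infinity.

For $i\in\mathbb Z^2$, set $x_i=(L/8)(i,0,\dots,0)$. Call $i$ *good* if the translate of $G_r$ by $x_i$ occurs, and *bad* otherwise. For each good $i$, fix a vacant path from $B(x_i,2r)$ to $\partial B(x_i,M)$.

If $i$ and $j$ are good neighbors, both of their paths start in $x_i+\Lambda(L/4)$ and leave $x_i+\Lambda(L)$. Their starting points are therefore joined inside $x_i+\Lambda(L)$. Thus an infinite path of good sites yields an unbounded vacant component in the slab with $w=L$.

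Let $q(n)$ be the probability that a path of bad sites, with diagonal steps allowed, joins $[-n,n]^2$ to the boundary of $[-2n,2n]^2$. Let $n\ge n_1=24d$. A path as in the definition of $q(10n)$ realizes two translates of the event defining $q(n)$. Their centers lie on the boundaries of $[-10n,10n]^2$ and $[-20n,20n]^2$, and can be chosen from sets of bounded size.

These two events depend on $V$ in two regions of diameter at most $CnL$, at distance at least $nL/2$ from each other. If we resample the balls that meet the first region, the second event becomes independent of the first. It is unchanged unless some old or new ball meets both regions. Consequently,
$$q(10n)\le C_1q(n)^2+C_1(nL)^{d-\kappa},$$
where $C_1$ does not depend on $r$.

We fix $r$ in our sequence so large that $C_1q(n_1)\le1/2$ and $C_1^2L^{d-\kappa}\le1/4$. The numbers $f_j=C_1q(10^jn_1)$ then satisfy
$$f_0\le1/2,\qquad f_{j+1}\le f_j^2+10^{j(d-\kappa)}/4.$$
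By induction, $f_j\le1/2$ for all $j$, so $f_j$ tends to $0$. Eventually $f_j\le10^{d-\kappa}/2$, and it follows that $f_j\le C10^{j(d-\kappa)}$.

Consider a circuit of bad sites around the origin whose largest sup norm lies in $[10n,100n]$. It realizes one of boundedly many translates of the event defining $q(n)$. Summing over $n=10^jn_1$ and using planar duality, we see that $[-m,m]^2$ meets an infinite path of good sites with probability at least $1-Cm^{d-\kappa}$. This proves percolation in the slab, and also (12).

By (12), we now have $\pi(r)\le Cr^{d-\kappa}$ for *all* large $r$. Since $r^{d-\kappa}\le M^{1-4d-s}$, (14) gives
$$P_{\lambda\nu}(U(L/4)^c)\le CM^{2-2d-s}.$$
Every large $n$ equals $L/4$ for some $r$, so (13) follows. $\square$

3.4. *Proof of subcritical behavior and conclusion.* The next lemma is stated in [11], where its proof is left to the reader. We recall the argument.

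LEMMA 3.9. *If $\lambda>\lambda^*(\nu_\rho)$, then $P_{\lambda\nu_\rho}(0\leftrightarrow\partial B(0,n))$ decays exponentially in $n$.*

PROOF. Denote this probability by $\theta_n(\lambda)$, with $\theta_0=1$, and let $\lambda$ vary in a compact interval of $]0,+\infty[$. Choose $k$ uniformly in $\{1,\dots,n\}$ and explore, cell by cell, the components of $V\cap B(0,n)$ that meet $\partial B(0,k)$. This decides the event.

A cell is examined only if it is within distance $\rho$ of that sphere or of those components. By the Harris–FKG inequality, this has probability at most $(C/n)\sum_{k<n}\theta_k$. By Russo's formula, the sum of the influences of the cells is at most $-C\theta_n'$. The OSSS inequality, in the form stated in [11], bounds $\theta_n(1-\theta_n)$ by the product of these two quantities. As $1-\theta_n\ge c$, we get
$$-\theta_n'\ge\frac{c\,n\,\theta_n}{\sum_{k<n}\theta_k}.$$
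By Lemma 3.1 of [10], such an inequality provides a threshold above which $\theta_n$ decays exponentially and below which $\lim_n\theta_n>0$. This threshold must be $\lambda^*(\nu_\rho)$. $\square$

PROOF OF THEOREM 2.1. By Lemma 3.8 with $s=0$, the set $V$ percolates under $P_{\lambda\nu}$ for every $\lambda<\lambda_\infty$. Hence $\lambda_\infty=\lambda^*(\nu)$, which is the last assertion. The same lemma then gives the second assertion.

If $\lambda>\lambda^*(\nu)$, then $\lambda>\lambda^*(\nu_\rho)$ for some $\rho$. Deleting the balls of radius larger than $\rho$ can only enlarge $V$, so Lemma 3.9 gives the first assertion. $\square$

PROOF OF THEOREM 2.2. For $\lambda>\lambda^*(\nu)$, the result follows from Theorem 2.1. Let $\lambda<\lambda^*(\nu)$. If $D>8\sqrt d\,n$, the component of the origin leaves $\Lambda(4n)$. If, in addition, $U(n)$ occurs and $B(0,n)\leftrightarrow\infty$, this component is unbounded. By (12) and (13),
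$$P_{\lambda\nu}(8\sqrt d\,n<D<\infty)\le Cn^{-s-1}.$$
Hence $D^s1_{D<\infty}$ is integrable. $\square$

REMARK. Two questions are left open. The first is whether Theorem 2.1 holds as soon as $E(R^d)$ is finite. The second is whether $V$ percolates at $\lambda^*(\nu)$. The Kozma–Nitzan inequality, which settles the analogous question for Bernoulli percolation (see [13]), does not apply directly here, because removing one ball can open several unrelated vacant channels.
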